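\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\Pr}{\operatorname{\bf Pr}}
\newcommand{\E}{\operatorname{\bf E}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\gnm}{G_{n,m}^{\delta\geq 3}}
\newcommand{\bx}{{\bf x}}
\newcommand{\bd}{{\bf d}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}

\begin{document}
\title{Hamilton cycles in random graphs with minimum degree at least 3: the full range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\gnm$ be a uniformly random graph on $[n]$ with $m$ edges and minimum degree at least 3. We prove that $\gnm$ is Hamiltonian w.h.p.\ for every $m\geq 3n/2$. The best previous result for $m=cn$, $c>3/2$, due to Anastos and Frieze, needed $c>2.662\ldots$. We also prove that w.h.p.\ the 3-core of the random graph process is Hamiltonian at all times at which it is non-empty, and we give a criterion for the Hamiltonicity of random graphs with a given degree sequence.
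\end{abstract}

\section{Introduction}
We study Hamilton cycles in $\gnm$, a graph drawn uniformly from those with vertex set $[n]$, exactly $m$ edges and no vertex of degree less than 3. The model is defined as soon as $m\geq 3n/2$. At $m=3n/2$ it is the random cubic graph, which Robinson and Wormald \cite{RW} showed to be Hamiltonian w.h.p. There is no monotonicity in $m$ to appeal to, and progress has come from the other end. Bollob\'as, Cooper, Fenner and Frieze \cite{BCFF} proved that $\gnm$ is Hamiltonian w.h.p.\ whenever $m\geq 64n$. For $m=cn$, Frieze \cite{F} lowered this to $c\geq 10$, and Anastos and Frieze \cite{AF} to $c>2.662\ldots$. The last constant comes from the work of Frieze and Pittel \cite{FP} on P\'osa rotations. Whether every $c>3/2$ suffices is the question raised in \cite{AF}, and it is listed as open in \cite{Fbib}. Anastos proved the analogous statement for minimum degree $k\geq 4$ in \cite{Acores}, and the existence of a 2-factor for $k=3$ in \cite{Afactor}. We settle the question.

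\begin{theorem}\label{th1}
For every $m=m(n)$ with $3n/2\leq m\leq\binom n2$, w.h.p.\ $\gnm$ is Hamiltonian.
\end{theorem}

The model is closely tied to the 3-core of the random graph process $(G_t)_{t\geq0}$. Given its vertex set and its number of edges, the 3-core of $G_t$ is a uniformly random graph of minimum degree at least 3. It was conjectured in \cite{BCFF} that for $k\geq3$ the $k$-core is Hamiltonian from the moment it appears, as part of a conjecture on packing Hamilton cycles. Krivelevich, Lubetzky and Sudakov \cite{KLS} proved Hamiltonicity for $k\geq 15$, and Anastos \cite{Acores} for $k\geq4$. We prove the remaining case.

\begin{theorem}\label{th2}
W.h.p., for every $t$, the 3-core of $G_t$ is either empty or Hamiltonian.
\end{theorem}

The method applies to other degree distributions. Say that $\bd=\bd(n)=(d_1,\ldots,d_n)$ is \emph{admissible with limit $D$} if its sum is even, every $d_v\geq3$, $\sum_v z^{d_v}=O(n)$ for some constant $z>1$, and the degree of a uniformly random vertex converges in distribution to $D$. For $x\in[0,1]$ put
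\begin{equation}\label{Phi}
\begin{gathered}
\mu=\E D,\qquad h(x)=\E\min\{2,\Bin(D,x)\},\qquad \hat x=h'(x)/\mu,\\
\Phi(x)=h(x)+h(\hat x)-\mu x\hat x.
\end{gathered}
\end{equation}

\begin{theorem}\label{th3}
Let $\bd$ be admissible with limit $D$. If $\Phi>2$ on $(0,1)$, then w.h.p.\ a uniformly random graph with degree sequence $\bd$ is Hamiltonian. The condition on $\Phi$ holds whenever the third derivative of $\psi(x)=\E x^D$ is log-concave on $(0,1)$.
\end{theorem}

For example, this covers all degree sequences with entries in $\{3,4\}$. The condition is close to necessary: if $\Phi(x)<2$ for some $x$, then a theorem of Salez \cite{S} (Theorem \ref{salez} below) shows that w.h.p.\ there is not even a 2-factor.

\section{Proof of Theorem \ref{th1}}
\subsection{The game plan}
For $\bx\in[n]^{2m}$, let $G_\bx$ be the multigraph on $[n]$ whose $i$th edge joins the \emph{tail} $x_{2i-1}$ to the \emph{head} $x_{2i}$. Paths and cycles ignore this orientation. An event holds \emph{quite surely} (q.s.) if it fails with probability $O(n^{-A})$ for every constant $A$. Throughout, $n$ is large and
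\[
\ell=\lceil\sqrt{\log n}\,\rceil,\qquad L=\lceil\log\log n\rceil .
\]
A cycle is \emph{short} if it has at most $\ell$ edges. The distance between two edges is the least distance between their ends, and a set of edges is \emph{scattered} if any two of them are at distance at least 20. We write $\ex(J)=|E(J)|-|V(J)|$.

All three theorems rest on the next lemma.

\begin{lemma}\label{key}
Let $n\leq m=O(n)$. Let $\bx$ be a random element of $[n]^{2m}$ whose distribution is invariant under all permutations of the $m$ heads. Then q.s.\ $G=G_\bx$ is Hamiltonian or violates one of the following.
\begin{enumerate}[{\bf P1}]
\item $G$ is simple, and every set of $k\leq\log^2n$ vertices spans at most $(1+\frac1{10\ell})k$ edges.
\item For every $k\geq1$, $G$ has at most $L^k$ connected unicyclic subgraphs with $k$ edges, and at most $nL^k$ subtrees with $k$ edges.
\item For every scattered set $S$ of at most $n/L$ edges and every $S^+\subseteq S$, there is a 2-factor $F$ of $G$ with $F\cap S=S^+$.
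\end{enumerate}
\end{lemma}

By {\bf P1}, a connected subgraph with fewer than $10\ell$ vertices has at most one cycle. Hence distinct short cycles are at distance more than $8\ell$. By {\bf P2} there are $n^{o(1)}$ short cycles.

The proof of Lemma \ref{key} uses no rotations. We set aside a random pool of edges whose heads can be reshuffled. In Section \ref{cover} we force a random part $S$ of the pool into a random 2-factor, and show that every cycle of the 2-factor is likely to meet $S$. Deleting $S$ then leaves a cover of $G$ by paths. A single reshuffle is unlikely to join these paths into one cycle, but in Section \ref{join} we use the freedom in the choice of $S$ to make many independent attempts.

Let $\bx(\bd)$ be a uniformly random sequence in which each $v$ occurs $d_v$ times. This is the configuration model, and it has the invariance required in Lemma \ref{key}. Section \ref{P3} proves the next two lemmas.

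\begin{lemma}\label{flex}
Let $\bd$ be admissible with limit $D$, and let $\Phi>2$ on $(0,1)$. Then q.s.\ $G_{\bx(\bd)}$ satisfies {\bf P3} or violates one of {\bf P1}, {\bf P2}.
\end{lemma}

\begin{lemma}\label{logc}
If $D$ is the limit of an admissible sequence and $\psi'''$ is log-concave on $(0,1)$, then $\Phi>2$ on $(0,1)$.
\end{lemma}

\subsection{Deducing the theorems}
We use Lemmas \ref{first} and \ref{degrees} from Section \ref{model}. For admissible $\bd$ we have $\sum d_v^2=O(n)$, so $G_{\bx(\bd)}$ is simple with probability $\Omega(1)$, see \cite{J}. Given that it is simple, it is uniform, and by Lemma \ref{first} it satisfies {\bf P1} and {\bf P2} w.h.p. Theorem \ref{th3} now follows from Lemmas \ref{key}--\ref{logc}.

Next we claim that for all constants $c$ and $A$, uniformly in $3n/2\leq m\leq cn$,
\begin{equation}\label{strong}
\Pr(\gnm\text{ satisfies {\bf P1} and {\bf P2} and is not Hamiltonian})=O(n^{-A}).
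\end{equation}
It is enough to prove this along subsequences on which $m/n$ converges. Condition on the degree sequence, which q.s.\ lies in the set $\cD_n$ of Lemma \ref{degrees}. Apply Lemmas \ref{key}--\ref{logc} to the member of $\cD_n$ for which the conditional probability is largest. The limit $D$ is truncated Poisson, so $\psi'''(x)$ is a multiple of $e^{\lambda x}$ and is log-concave. This proves \eqref{strong}. The same conditioning shows that {\bf P1} and {\bf P2} hold w.h.p. We obtain Theorem \ref{th1} for $m\leq64n$, and \cite{BCFF} covers all larger $m$.

For Theorem \ref{th2}, fix a constant $c$. By Lemma \ref{first}, w.h.p.\ every non-empty subgraph of $G_{cn}$ with minimum degree at least 3 has $\nu\geq\eta n$ vertices, and satisfies {\bf P1} and {\bf P2} with $\nu$ in place of $n$. For each $t\leq cn$, condition on the vertex set and the number of edges of the 3-core of $G_t$, and apply \eqref{strong} with $A=2$. A union bound proves Theorem \ref{th2} for $t\leq cn$. Later times are treated in Section \ref{late}.

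\section{Random Sequence Model}\label{model}
This section collects two standard estimates.

\begin{lemma}\label{first}
Let $G=G_{\bx(\bd)}$ with $\bd$ admissible, or let $G=G_{cn}$ with $c$ constant. There is a constant $\eta>0$ such that the following hold.
\begin{enumerate}[{\bf (a)}]
\item W.h.p.\ the edge bound in {\bf P1} holds, and {\bf P2} holds with the stronger bounds $(L-1)^k$ and $\eta n(L-1)^k$.
\item Q.s.\ every set of $k$ vertices with $\log^2n\leq k\leq\eta n$ spans at most $1.01k$ edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N_{j,k}$ count the subgraphs with $j$ vertices, none isolated, and $k$ edges. In the configuration model such a subgraph is determined by its $2k$ half-edges. The number of sets of $2k$ half-edges lying at exactly $j$ vertices is at most $(z-1)^{-2k}(\sum_vz^{d_v})^j/j!$. A given set is paired within itself with probability $\binom mk/\binom{2m}{2k}\leq(k/m)^k$. Since $j\leq 2k$ and $(k/j)^j\leq e^k$, there is a constant $c_0\geq1$ with
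\begin{equation}\label{Njk}
\E N_{j,k}\leq c_0^k(k/n)^{k-j}.
\end{equation}
In $G_{cn}$ the same bound follows from $\E N_{j,k}\leq\binom nj\frac{(j^2/2)^k}{k!}(3c/n)^k$. The cases $j=k$ and $j=k+1$, with Markov's inequality, give the claim about {\bf P2}.

Suppose that $i$ vertices span more than $(1+\e)i$ edges, where $\e\leq1$. Then $N_{j,k}>0$ for some $j,k$ with $i<k\leq3i$ and $k-j\geq\max\{1,\e k/2\}$. For these, \eqref{Njk} is at most $(c_0^{2/\e}k/n)^{k-j}$. Summing with $\e=1/(10\ell)$ completes (a), and summing with $\e=1/100$ gives (b).
\end{proof}

\begin{lemma}\label{degrees}
Let $m\geq3n/2$ and $m/n\to c$. Let $D$ be a Poisson$(\lambda)$ variable conditioned to be at least 3, where $\E D=2c$. (If $c=3/2$ then $\lambda=0$ and $D=3$.) There are sets $\cD_n$ that q.s.\ contain the degree sequence of $\gnm$, such that every choice of $\bd(n)\in\cD_n$ is admissible with limit $D$.
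\end{lemma}
\begin{proof}
We may assume that $2m>3n$. As in \cite{AF}, let $\bx$ be uniform among the sequences in $[n]^{2m}$ in which each vertex occurs at least three times. Given that $G_\bx$ is simple, it is distributed as $\gnm$. Its degrees are distributed as independent truncated Poisson variables $Z_1,\ldots,Z_n$ of mean $2m/n$, conditioned on $\sum Z_v=2m$. This event has probability $\Omega(n^{-1/2})$ by the local limit estimates in \cite{PW}.

Let $\cD_n$ consist of the sequences with sum $2m$ and entries at least 3 in which $\sum2^{d_v}\leq n(1+\E2^{Z_1})$ and each $k$ occurs with frequency within $n^{-1/3}$ of $\Pr(Z_1=k)$. Independent $Z_v$ meet these last two conditions q.s., because every moment of $2^{Z_1}$ is bounded and by Hoeffding's inequality. So the degree sequence of $G_\bx$ is q.s.\ in $\cD_n$. In particular $G_\bx$ is simple with probability $\Omega(1)$, and the lemma follows.
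\end{proof}

\section{Covering the graph with paths}\label{cover}
In this section and the next, $\bx$ and $G=G_\bx$ are as in Lemma \ref{key}. Edges are identified with their indices in $[m]$.

\subsection{The pool}
Let $\rho=(\log n)^{-1/8}$ and $p=\rho/(2L)$. Independently, colour each edge red with probability $p$, blue with probability $\rho-p$, and leave it uncoloured otherwise. Denote the colouring by $\xi$. The coloured edges form the set $M$ of \emph{marked} edges.

A \emph{port} is a half-edge of a marked edge. It is \emph{lonely} if, in $G-M$, every other port is at distance at least 20 from it. The \emph{pool} $P$ consists of the marked edges both of whose ports are lonely. It is scattered in $G$, because a shortest path from a marked edge to the other marked edges lies in $G-M$. Let $H=G-P$, and let $S$ be the set of red edges in $P$.

Permuting the heads of the pool edges changes neither $G-M$ nor the positions of the ports. So it leaves $P$ unchanged, and we have the following property.
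\begin{itemize}
\item[{\bf (R)}] Given $\xi$, $P$, $H$, the tails of the pool edges and the set of their heads, all assignments of these heads to the pool edges are equally likely.
\end{itemize}

For $T\subseteq P$, let $V(T)$ be the set of the $2|T|$ ends of its edges. We call $T$ \emph{linkable} in a graph $H'$ on $[n]$ if $H'$ contains $|T|$ vertex disjoint paths that cover $[n]$ and whose set of endpoints is $V(T)$. Such a system of paths is a \emph{linkage}. Note that linkability depends on $T$ only through $V(T)$.

\begin{lemma}\label{link}
Q.s.\ $\bx$ has the following property. If $G$ satisfies {\bf P1}--{\bf P3}, then with probability $1-o(1)$ over $\xi$ we have $|P|\sim\rho m$, $|S|\sim|P|/(2L)$, and $S$ is linkable in $H$. The error terms are uniform in $\bx$.
\end{lemma}

\subsection{Edges far from the marks}
Call $\xi$ \emph{thin} if fewer than $10^{-5}k$ edges are marked in every connected unicyclic subgraph with $k$ edges, and in every subtree with $k\geq\log n$ edges. If {\bf P2} holds, the probability that $\xi$ is not thin is at most
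\begin{equation}\label{thin}
\sum_{k\geq1}(2L\rho^{10^{-5}})^k+n\sum_{k\geq\log n}(2L\rho^{10^{-5}})^k=o(1).
\end{equation}
An edge is \emph{remote} if it is at distance at least 20 from every marked edge.

\begin{lemma}\label{remote}
Suppose that {\bf P1} holds and $\xi$ is thin. Let $C$ be a cycle of $G$.
\begin{enumerate}[{\bf (a)}]
\item If $C$ is short, then it contains a remote edge.
\item Otherwise $C$ contains a scattered set $I$ of at least $\ell/400$ remote edges, none of which lies on a short cycle.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q=C$ if $|C|\leq2\log n$, and otherwise let $Q$ be a subpath of $C$ with $\lceil\log n\rceil$ edges. Let $k=|V(Q)|$. In case (a), suppose that $C$ has no remote edge and put $I=\emptyset$. In case (b), let $I$ be a maximal scattered set of remote edges of $C$ that lie on no short cycle, and suppose that $|I|<k/400$. As $k>\ell$ in case (b), it is enough to reach a contradiction in both cases.

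Let $Z$ be the set of ends of the edges in $M\cup I$. We claim that at least $k/2$ vertices of $Q$ are within distance 20 of $Z$. This is clear in case (a). In case (b), by maximality, it holds for every vertex of $Q$ that is on no short cycle. If $k\leq8\ell$, then $Q=C$ meets no short cycle, by {\bf P1}. If $k>8\ell$, split $Q$ into at most $k/(4\ell)$ subpaths with at most $8\ell$ vertices each. Each meets at most one short cycle, so at most $k/4$ vertices of $Q$ are on short cycles. The claim follows.

Take a breadth first search forest rooted at $Z$. Let $W$ be the union of the paths in it from these vertices of $Q$ to their roots, and suppose that $W$ has $a$ components. The components of $Q\cap W$ are paths with at most 41 vertices, so there are at least $k/82$ of them. Since $Q\cup W$ has at most $21k$ vertices, {\bf P1} gives
\[
\frac{21k}{10\ell}\geq\ex(Q\cup W)=\ex(Q)+\ex(W)-\ex(Q\cap W)\geq\ex(Q)-a+\frac k{82}.
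\]
Here either $\ex(Q)=0$, or $\ex(Q)=-1$ and $k>\log n$. Thus $a\geq k/100$. So at least $k/200$ edges of $M\cup I$ meet $Q\cup W$, and at least $k/400$ of them are marked.

Adding $\lceil k/400\rceil$ of these marked edges gives a connected graph with at most $22k$ vertices. By {\bf P1}, we can delete $O(k/\ell)$ edges outside $Q$ to leave a connected unicyclic graph if $Q$ is a cycle, or a tree if $Q$ is a path. The result has at most $22k$ edges, of which at least $k/500$ are marked. This contradicts thinness.
\end{proof}

\subsection{Proof of Lemma \ref{link}}
Let $\cF(\xi)$ be the set of spanning subgraphs of $H$ that have degree 1 on $V(S)$, degree 2 elsewhere, and no short cycle. If it is non-empty, choose $F\in\cF(\xi)$ uniformly. Let $X$ be the number of cycles of $F$, and let $Y$ be the number of cycles of the 2-factor $F\cup S$ that meet $S$. If $\cF(\xi)=\emptyset$, put $X=Y=0$.

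The family $\cF(\xi)$ depends only on $H$ and $V(S)$. By {\bf (R)}, the heads of $S$ are therefore uniformly assigned even when $F$ is given. Reveal them one tail at a time. When $i$ edges remain, at most one of the $i$ available heads closes a cycle. Hence
\[
\E2^Y\leq\E\prod_{i=1}^{|S|}\left(1+\frac1i\right)\leq n.
\]
By the inequalities of Jensen and Markov, q.s.
\begin{equation}\label{Y}
\E(Y\mid\bx)\leq\log^2n.
\end{equation}
Fix $\bx$ satisfying \eqref{Y} and {\bf P1}--{\bf P3}. From now on only $\xi$ and $F$ are random.

A marked edge outside $P$ either lies on a cycle of length at most 20, or is an end edge of a path with at most 21 edges whose two end edges are marked. By {\bf P2}, the expected number of such edges is $O(L^{20}+nL^{21}\rho^2)=o(\rho n)$. So w.h.p.\ $|P|\sim|M|\sim\rho m$ and $|S|\sim|P|/(2L)$.

Suppose also that $\xi$ is thin. Choose a remote edge on each short cycle. Together with $P$, these edges form a scattered set of size at most $n/L$. By {\bf P3}, some 2-factor meets this set exactly in $S$, and deleting $S$ from it gives a member of $\cF(\xi)$. So w.h.p.\ $\cF(\xi)\neq\emptyset$, and it remains to show that w.h.p.\ $X=0$.

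The pair $(\xi,F)$ has probability $w(\xi,F)=\Pr(\xi)/|\cF(\xi)|$. Let $\xi$ be thin, let $F\in\cF(\xi)$, and let $C$ be a cycle of $F$. Let $I=I(\xi,C)$ be as in Lemma \ref{remote}(b). For a non-empty $I'\subseteq I$, obtain $\xi'$ from $\xi$ by colouring $I'$ red, and let $F'=F-I'$.

The new ports are lonely, because $I'$ is scattered and remote and its edges lie on no short cycle. The old ports keep their status, because no path of length less than 20 from an old port reaches $I'$. So $P$ and $S$ become $P\cup I'$ and $S'=S\cup I'$, and $F'\in\cF(\xi')$. Moreover, adding $I'$ maps $\cF(\xi')$ injectively into $\cF(\xi)$, since it cannot create a short cycle. Thus $|\cF(\xi')|\leq|\cF(\xi)|$, and
\[
w(\xi',F')\geq p^{|I'|}w(\xi,F).
\]
Now $C$ is a cycle of $F'\cup S'$ with $C\cap S'=I'$. So it is counted by $Y$ for the pair $(\xi',F')$, and $(\xi',F',C)$ determines $(\xi,F,C,I')$. Summing over all choices gives
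\[
\left((1+p)^{\ell/400}-1\right)\E\left(X\,{\bf 1}_{\xi\text{ thin}}\mid\bx\right)\leq\E(Y\mid\bx)\leq\log^2n.
\]
Since $p\ell\geq(\log n)^{1/3}$, this and \eqref{thin} show that w.h.p.\ $X=0$. Then $F$ is a linkage for $S$.\qed

\section{Joining the paths}\label{join}
We now complete the proof of Lemma \ref{key}. Let
\[
y=\lceil n^{1/20}\rceil,\qquad s=y^2,\qquad N=|S|.
\]
Say that there is \emph{room} if $N\geq s^2$ and $LN+2s^5\leq|P|$. In that case write $N=rs+N_*$, where $s^2\leq N_*<s^2+s$. Using only $P$ and $N$, choose uniformly at random the following disjoint subsets of $P$, which we call \emph{groups}:
\begin{itemize}
\item $L$ groups of size $s$ at each of the levels $1,\ldots,r$;
\item $s^3$ groups of size $N_*$ at level $r+1$.
\end{itemize}
For $0\leq j\leq r$, let $H_j$ be $H$ together with all groups of level at most $j$. Let $\Omega_j$ be the family of unions of one group from each of the levels $j+1,\ldots,r+1$. Let $b_j$ be the proportion of the members of $\Omega_j$ that are not linkable in $H_j$. Finally, let $\cE$ be the event that there is room and $b_0\leq1/2$.

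Given $\bx$, $M$ and $N$, each member of $\Omega_0$ is a uniformly random $N$-subset of $P$, and so is $S$. By Lemma \ref{link} and Markov's inequality, q.s.\ either $G$ violates one of {\bf P1}--{\bf P3} or $\Pr(\cE\mid\bx)\geq1/2$. It is therefore enough to show that
\begin{equation}\label{goal}
\Pr(\cE\text{ occurs and }G\text{ is not Hamiltonian})=n^{-\Omega(L)}.
\end{equation}

Condition on $M$, $P$ and $N$, and assume that there is room. Let $\cA_j$ be the information consisting of the groups, the graph $H_j$, the tails of all pool edges, and the \emph{set} of heads of each group. Then $b_j$ is determined by $\cA_j$, and $\cE$ by $\cA_0$. By {\bf (R)}, given $\cA_j$, the heads within the groups of level greater than $j$ are assigned uniformly, and independently for different groups.

Let $1\leq j\leq r$. For each $T\in\Omega_{j-1}$ that is linkable in $H_{j-1}$, choose a linkage by a fixed rule depending only on $H_{j-1}$ and $V(T)$. Let $B$ be the level $j$ group in $T$. Call a path of the linkage \emph{inner} if both of its endpoints are in $V(B)$. Call $T$ \emph{crowded} if it is linkable and has at least $y$ inner paths. This is determined by $\cA_{j-1}$.

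\begin{lemma}\label{trial}
Let $T$ be the member of $\Omega_{j-1}$ given by a fixed choice of group labels.
\begin{enumerate}[{\bf (a)}]
\item $\Pr(T\text{ is crowded})\leq e^{-y}$.
\item Suppose that $T$ is linkable in $H_{j-1}$ and not crowded. Given $\cA_{j-1}$, with probability at least $1-1/y$, adding $B$ to the linkage gives a linkage for $T\setminus B$ in $H_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Condition on $H_{j-1}$, on $T$, and on the tails and the set of heads of $T$, but not on the division of $T$ into groups. This determines the linkage. By {\bf (R)}, the tails and the heads of $B$ are independent uniform $s$-subsets of the tails and the heads of $T$. As $|T|\geq s^2$, the probability of having $y$ inner paths is at most
\[
\binom{|T|}y\left(\frac s{|T|}\right)^{2y}\leq\left(\frac ey\right)^y\leq e^{-y}.
\]

(b) While an inner path exists, reveal the edge of $B$ at one of its endpoints. If $i$ edges of $B$ remain, this closes a cycle with probability at most $1/i$. Otherwise two paths merge, and the number of inner paths falls by one. Once there are no inner paths, the remaining edges cannot close a cycle. So no cycle is formed with probability at least
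\[
\prod_{i=s-y+1}^s\left(1-\frac1i\right)=1-\frac ys=1-\frac1y.\qedhere
\]
\end{proof}

We follow a high moment of $b_j$ through the levels. Let $q=\lfloor\frac L2\log y\rfloor$, and choose $T_1,\ldots,T_q$ independently and uniformly from $\Omega_j$. Then $b_j^q$ is the probability, over this choice, that no $T_i$ is linkable in $H_j$. Let $u_i$ be the number of level $j$ groups $B$ for which $T_i\cup B$ is linkable in $H_{j-1}$, and let $u=\max u_i$.

Suppose that none of the $qL$ sets $T_i\cup B$ is crowded. Apply Lemma \ref{trial}(b) to a $T_i$ with $u_i=u$, and use the independence of the groups. Given $\cA_{j-1}$, the probability that no $T_i$ is linkable in $H_j$ is at most
\[
y^{-u}\leq\left(1-\frac uL\right)^q+y^{-L/2}\leq\prod_{i=1}^q\left(1-\frac{u_i}L\right)+e^{-q}.
\]
For the first inequality when $u\leq L/2$, we used $1-u/L\geq e^{-2u/L}$. The average of the product over $T_1,\ldots,T_q$ is exactly $b_{j-1}^q$. Together with Lemma \ref{trial}(a), this gives
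\[
\E(b_j^q{\bf 1}_\cE)\leq\E(b_{j-1}^q{\bf 1}_\cE)+e^{-q}+qLe^{-y}\leq\E(b_{j-1}^q{\bf 1}_\cE)+2e^{-q}.
\]
Hence $\E(b_r^q{\bf 1}_\cE)\leq2^{-q}+2ne^{-q}$, and
\[
\Pr(\cE\text{ and }b_r>3/4)\leq(4/3)^q(2^{-q}+2ne^{-q})=n^{-\Omega(L)}.
\]

Finally, suppose that $b_r\leq3/4$ and condition on $\cA_r$. At least $s^3/4$ groups of level $r+1$ are linkable in $H_r$. Reveal the edges of such a group one at a time. They join its linkage into a Hamilton cycle with probability at least $\prod_{i=2}^{N_*}(1-1/i)=1/N_*\geq1/(2s^2)$. These trials are independent, so they all fail with probability at most $e^{-s/8}$. This proves \eqref{goal} and Lemma \ref{key}.\qed

\section{P3 of Lemma \ref{key}}\label{P3}
\subsection{The function $\Phi$}
Let $m_2(G)$ be the largest number of edges in a subgraph of $G$ with maximum degree at most 2.

\begin{theorem}[Salez {\cite[Theorem 1]{S}}]\label{salez}
Let $(\Gamma_n)$ be graphs with $O(|V(\Gamma_n)|)$ edges. Suppose that they converge locally to the unimodular Galton--Watson tree with degree distribution $D$, where now $D$ may take any non-negative integer values. Then, with $\Phi$ as in \eqref{Phi},
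\[
2m_2(\Gamma_n)/|V(\Gamma_n)|\to\min_{x\in[0,1]}\Phi(x).
\]
\end{theorem}

In the notation of \cite{S}, $\hat x=f_2(x)$ and $h(x)=2(1-g_2(x))+\mu xf_2(x)$. The configuration model converges locally in probability to this tree, and has $o(n)$ loops and multiple edges w.h.p. So for that model the conclusion holds in probability and in mean.

Now let $D$ be the limit of an admissible sequence. Then $h$ is smooth on $[0,1]$, and
\begin{equation}\label{ends}
h(0)=0,\quad h(1)=2,\quad h'(0)=\mu,\quad h'(1)=0,\quad\Phi(0)=\Phi(1)=2.
\end{equation}
Lemma \ref{logc} is an analogue of the log-concavity conditions for large matchings in \cite{BF,BLS}.

\begin{proof}[Proof of Lemma \ref{logc}]
Let $g(x)=1-\hat x$. Then $g(0)=0$, $g(1)=1$ and $g'(x)=x\psi'''(1-x)/\mu$. We first prove an inequality of Moore--Shannon type \cite{MS}:
\begin{equation}\label{MS}
\frac{g'(x)}{g(x)}+\frac{g'(x)}{1-g(x)}>\frac1x+\frac1{1-x}\qquad(0<x<1).
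\end{equation}
Fix $x$. Since $\psi'''$ is non-decreasing and log-concave, there is $\lambda\geq0$ with $g'(u)\leq g'(x)(u/x)e^{-\lambda(u-x)}$ for all $u\in[0,1]$. Put $t=\lambda x$. Integrating over $[0,x]$ gives
\[
\frac{g'(x)}{g(x)}\geq\frac{a(t)}x,\qquad\text{where }a(t)=\frac{t^2}{e^t-1-t},\quad a(0)=2.
\]
Put $\kappa=(t-1)/x$. As $u/x\leq e^{(u-x)/x}$, integrating over $[x,1]$ gives
\[
\frac{g'(x)}{1-g(x)}\geq\left(\int_0^{1-x}e^{-\kappa v}\,dv\right)^{-1}\geq\frac1{1-x}+\frac{t-1}{2x}.
\]
The last step uses $w/(1-e^{-w})\geq1+w/2$, which holds for all real $w$. So \eqref{MS} follows from $a(t)+(t-1)/2>1$. This is clear for $t\geq3$. For $t<3$ it follows from $a(t)\geq2-2t/3$, which holds because
\[
(2-2t/3)(e^t-1-t)=t^2+\sum_{k\geq3}\frac{2t^k}{k!}\left(1-\frac k3\right)\leq t^2.
\]

By \eqref{MS}, in the coordinate $\log(x/(1-x))$ the map $x\mapsto\hat x$ has derivative less than $-1$. Its second iterate $\theta$ thus has derivative greater than 1. So $x-\theta(x)$ vanishes at most once in $(0,1)$, and it can only change sign from positive to negative. Differentiating \eqref{Phi} gives $\Phi'(x)=\mu g'(x)(x-\theta(x))$. As $\Phi(0)=\Phi(1)=2$, we conclude that $\Phi>2$ on $(0,1)$.
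\end{proof}

\subsection{Large sets}
For the rest of this section, $\bd$ is as in Lemma \ref{flex} and $G=G_{\bx(\bd)}$. Write $d(A)$ for the sum of the degrees in $A$. For disjoint vertex sets $A,B$, let
\[
\varphi(A,B)=2|A|-2|B|+d(B)-e(A,B),\qquad\Lambda(A,B)=d(A)+d(B)-2e(A,B).
\]

\begin{lemma}\label{large}
For every $\beta>0$ there is $\gamma>0$ such that q.s.\ the following hold.
\begin{enumerate}[{\bf (a)}]
\item At least $\gamma n$ edges leave every set $X$ with $\beta n\leq|X|\leq(1-\beta)n$.
\item $\Lambda(A,B)\geq\gamma n$ whenever $|A\cup B|\geq\beta n$.
\item $\varphi(A,B)\geq\gamma n$ whenever $|A\cup B|\geq\beta n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\gamma\leq\beta$. If (a) or (b) fails, we have a partition of $[n]$ into classes $V_i$, namely $X$ and its complement, or $A$, $B$ and the rest. For all but $\gamma n$ edges, the class of the head is the image of the class of the tail under a fixed permutation. This is the identity in (a), and the exchange of $A$ and $B$ in (b). Write $d(V_i)=2m\alpha_i$. Two classes have degree sum at least $\beta n$; in (b) this is because $|d(A)-d(B)|\leq\Lambda(A,B)$. So $\max\alpha_i\leq1-\beta n/(2m)$.

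Fix the partition, and replace each entry of $\bx$ by its class. The resulting word is uniform among $e^{2m\mathcal H(\alpha)-O(\log n)}$ words, where $\mathcal H$ denotes entropy. In a bad word, the tails determine the heads up to $e^{\kappa n}$ choices and vice versa, where $\kappa\to0$ as $\gamma\to0$. By concavity, the class frequencies of either the tails or the heads have entropy at most $\mathcal H(\alpha)$. So there are at most $n^{O(1)}e^{\kappa n+m\mathcal H(\alpha)}$ bad words, and the probability of a bad word is at most
\[
n^{O(1)}e^{\kappa n-m\mathcal H(\alpha)}=n^{O(1)}e^{\kappa n}\prod_i\prod_{v\in V_i}\alpha_i^{d_v/2}\leq n^{O(1)}e^{\kappa n}\prod_i\alpha_i^{3|V_i|/2}.
\]
Summed over the partitions with a given $\alpha$, the last product is at most $(\sum\alpha_i^{3/2})^n\leq(\max\alpha_i)^{n/2}$. There are $n^{O(1)}$ choices of $\alpha$, so (a) and (b) hold for small $\gamma$.

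For (c) we apply Theorem \ref{salez} to a perturbed graph. Fix $0<\e<1/2$. Independently with probability $\e$, detach each half-edge from its vertex and give it a new vertex of its own, called a \emph{leaf}. The result $G^\e$ is again a configuration model. Give the original vertices capacity 2 and the leaves capacity 1. Let $\Delta$ be the total capacity minus $2m_2(G^\e)$. By Theorem \ref{salez},
\[
\E\Delta/n\to2+\e\mu-\min\Phi_\e,
\]
where $\Phi_\e$ is defined by \eqref{Phi} with the same $\mu$ and with $h$ replaced by $h_\e(x)=h((1-\e)x)+\e\mu x$.

Uniformly on $[0,1]$ we have $\Phi_\e=\Phi+\e\Psi+O(\e^2)$, where $\Psi$ is the continuous function
\[
\Psi(x)=x(\mu-h'(x))+\hat x(\mu-h'(\hat x))+(h'(\hat x)-\mu x)\,\frac{\partial}{\partial\e}\frac{h_\e'(x)}\mu\bigg|_{\e=0}.
\]
By \eqref{ends}, $\Psi(0)=\Psi(1)=\mu$. Since $\Phi$ attains its minimum 2 only at 0 and 1, it follows that $\min\Phi_\e=2+\e\mu+o(\e)$ as $\e\to0$. We can therefore fix $\e$ so that $\E\Delta\leq\e\gamma n/8$ for large $n$, with $\gamma$ as in (b). Exchanging two entries of $\bx$ changes $\E(\Delta\mid\bx)$ by $O(1)$. So by Azuma's inequality, q.s.\ $\E(\Delta\mid\bx)\leq\e\gamma n/4$.

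Now fix $\bx$, $A$ and $B$, and let $\mathcal L$ be the set of leaves adjacent to $A$. In a subgraph of $G^\e$ with maximum degree at most 2, at most $2|A|$ edges join $B\cup\mathcal L$ to $A$. Counting the unused capacity in $B\cup\mathcal L$, we get
\[
\Delta\geq2|B|+|\mathcal L|-2|A|-\sum_{v\in B}d_{G^\e-A}(v).
\]
The expectation of $|\mathcal L|$ is $\e(1-\e)d(A)$, and that of the sum is $(1-\e)(d(B)-e(A,B))+\e(1-\e)e(A,B)$. Hence
\[
\E(\Delta\mid\bx)\geq-\varphi(A,B)+\tfrac\e2\Lambda(A,B).
\]
With (b), this gives $\varphi(A,B)\geq\e\gamma n/4$ whenever $|A\cup B|\geq\beta n$. Replacing $\gamma$ by $\e\gamma/4$ completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{flex}}
Assume {\bf P1} and {\bf P2}. By Lemmas \ref{first} and \ref{large}, we may choose constants $\eta,\gamma_1,\beta,\gamma_2>0$, in this order and with $\beta<\eta/4$, and assume the following.
\begin{enumerate}[(i)]
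\item Every set of $k\leq\eta n$ vertices spans at most $1.01k$ edges.
\item At least $\gamma_1n$ edges leave every set $X$ with $\eta n/4\leq|X|\leq n-\eta n/4$.
\item $d(U)\leq\gamma_1n/2$ whenever $|U|<\beta n$. (This follows from $\sum d_v^2=O(n)$.)
\item $\varphi(A,B)\geq\gamma_2n$ whenever $|A\cup B|\geq\beta n$.
\end{enumerate}

Let $S^+\subseteq S$ be as in {\bf P3}. Put $G'=G-S$, and let $e'$ count edges of $G'$. Let $f(v)=1$ at the ends of the edges of $S^+$, and $f(v)=2$ elsewhere. We need a spanning subgraph of $G'$ with degrees $f$. By Tutte's theorem \cite{T}, one exists if and only if, for all disjoint $A,B$,
\[
\delta(A,B):=f(A)-f(B)+\sum_{v\in B}d_{G'-A}(v)-\omega(A,B)\geq0.
\]
Here $\omega(A,B)$ is the number of components $K$ of $G'-A-B$ for which $f(K)+e'(K,B)$ is odd. Also $\delta(A,B)$ has the parity of $f([n])$, which is even. So it is enough to show that $\delta(A,B)\geq-1$. Let $U=A\cup B$.

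\medskip\noindent{\bf Case 1: $|U|\geq\beta n$.}
Let $\delta_0=\varphi-\omega_0$ be the corresponding quantity for $G$ and $f\equiv2$. It is always even, and $\delta(A,B)\geq\delta_0(A,B)-4|S|$.

Suppose that some $v\notin U$ has at most one neighbour outside $U$. Move it to $A$ if it has at least two neighbours in $B$, and to $B$ otherwise. This does not increase $\varphi$, and it lowers $\omega_0$ by at most one. By parity, it does not increase $\delta_0$. Repeat for as long as possible. At the end every component of $G-U$ contains a cycle, so $\omega_0\leq n/\ell+n^{o(1)}$. By (iv), the original pair has $\delta(A,B)\geq\gamma_2n-o(n)>0$.

\medskip\noindent{\bf Case 2: $|U|<\beta n$.}
By (iii), fewer than $\gamma_1n$ edges of $G$ leave any union of components of $G'-U$. Adding the components one at a time and using (ii), we see that one of them has more than $n-\eta n/2$ vertices. Let $W$ be the set of vertices outside it. Then (i) applies to all subsets of $W$.

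For a component $J$ of $G[W]$, let $A_J=A\cap V(J)$, $B_J=B\cap V(J)$ and $C_J=V(J)\setminus U$. Let $\omega_J$ be the number of components of $G'[C_J]$, and put
\[
\delta_J=f(A_J)-f(B_J)+\sum_{v\in B_J}d_{G'-A}(v)-\omega_J.
\]
Then $\delta(A,B)\geq\sum_J\delta_J-1$, so it is enough to show that every $\delta_J\geq0$.

Let $a,b,c$ be the sizes of $A_J,B_J,C_J$. Let $t_A,t_B,t_C$ be the numbers of ends of edges of $S$ in these sets, and let $\sigma$ be the number of edges of $S$ that meet $J$. Since $G$ has minimum degree at least 3,
\begin{align*}
\delta_J&\geq2a+b-e'(A_J,B_J)-\omega_J-t_A-t_B,\\
e'(J)&\geq e'(A_J,B_J)+e'(B_J)+3c-t_C-e'(C_J).
\end{align*}
Also $e'(J)+t_A+t_B+t_C=a+b+c+\ex(J)+\sigma$. Combining these three relations,
\[
\delta_J\geq a+e'(B_J)+\big(2c-e'(C_J)-\omega_J\big)-\ex(J)-\sigma.
\]
A component of $G'[C_J]$ with $k$ vertices contributes at least $k/2$ to the bracket. This is clear for $k\leq2$, and it follows from (i) for $k\geq3$. Let $Z$ consist of $A_J$, $C_J$ and one end of each edge of $G'[B_J]$, and let $\zeta=|Z|$. Then $Z$ meets every edge of $G'$ in $J$, and
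\begin{equation}\label{dJ}
\delta_J\geq\zeta/2-\ex(J)-\sigma.
\end{equation}

If $\zeta=0$, then $J$ is a single vertex or a single edge of $S$. So $\ex(J)=-1$, $\sigma\leq1$ and $\delta_J\geq0$. Assume then that $\zeta\geq1$.

If $\sigma\geq2$, then from each edge of $S$ meeting $J$ take a shortest path in $J$ to the other edges of $S$. This path lies in $G'$ and has length at least 20. Its first ten vertices include five members of $Z$, and these sets of ten vertices are disjoint because $S$ is scattered. So in all cases $\sigma\leq\max\{1,\zeta/5\}$.

To bound $\ex(J)$, consider the vertices of $J$ that are neither in $Z$ nor ends of edges of $S$. All their neighbours in $J$ lie in $Z$. Delete those with at most one such neighbour; this does not lower $\ex(J)$. If $k$ of them remain, then $2k\leq1.01(\zeta+k)$ by (i), so $k\leq2\zeta$. Applying (i) to what is left of $J$ gives $\ex(J)\leq0.01(3\zeta+2\sigma)$. Therefore
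\[
\ex(J)+\sigma\leq0.03\zeta+1.02\max\{1,\zeta/5\}<\zeta/2+1.
\]
By \eqref{dJ}, the integer $\delta_J$ is greater than $-1$, as required.\qed

\section{The 3-core at later times}\label{late}
It remains to prove Theorem \ref{th2} for $t\geq cn$, where we are free to take the constant $c$ large. Here classical methods suffice. We use a variant of the strong core of \cite{Along}, followed by the booster argument described in \cite{K}.

Generate the process from independent uniform labels in $[0,1]$ on the pairs of vertices. Let $G(d)$ consist of the pairs with label at most $d/n$. W.h.p.\ $G(c)\subseteq G_{cn}$, and $G(2\log n)$ is Hamiltonian with minimum degree at least 3. So Theorem \ref{th2} follows by applying the next lemma with $d=c,2c,4c,\ldots$.

\begin{lemma}
Let $c$ be a sufficiently large constant and $c\leq d\leq2\log n$. With probability $1-O(n^{-1/2})$, every graph $G$ with $G(d)\subseteq G\subseteq G(2d)$ has a Hamiltonian 3-core.
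\end{lemma}
\begin{proof}
Call a vertex \emph{poor} if its degree in $G(d)$ is less than 20. Routine first moment bounds show that the following hold with probability $1-O(n^{-1/2})$.
\begin{enumerate}[{\bf D1}]
\item In $G(2d)$, every set of $k\leq n/d^{20}$ vertices spans at most $1.1k$ edges, and every set of at most $2n/d^{30}$ vertices has degree sum at most $n/d^{25}$.
\item There are at most $n/d^{30}$ poor vertices.
\item No connected subgraph of $G(2d)$ with $k\leq n/2$ vertices and $k+1$ edges contains $k/6$ or more poor vertices. (The expected number is at most $\frac{2d}n\sum_kk^2(4ed\,e^{-d/18})^k$.)
\item $G(\sqrt d)$ has at most $0.6\sqrt d\,n$ edges, and in it every set of $k$ vertices with $n/(3d^{20})\leq k\leq n/10$ has at least $3k$ outside neighbours.
\end{enumerate}

{\bf Step 1: isolating the poor vertices.}
In this step, neighbourhoods are taken in $G(2d)$. Start with $R$ equal to the set of poor vertices. While some $v\notin R$ has ten neighbours in $R\cup N(R)$, add $v$ to $R$ and call ten such neighbours its \emph{witnesses}. For the final $R$, let $J$ be the graph on $R\cup N(R)$ formed by the edges of $G(2d)$ that meet $R$.

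Every component of $J$ contains a poor vertex. Suppose that one contains $k$ poor vertices and at least $k$ added vertices. Let $X$ consist of its poor vertices and its first $k$ added vertices. Let $W$ be the set of their witnesses outside $X$, so that $|W|\leq10k$. There are at least $5k$ edges from added vertices of $X$ to their witnesses. Each $w\in W$ supplies one more edge, to its earliest neighbour in $R$, which lies in $X$. So $X\cup W$ spans at least $5k+|W|>1.1(2k+|W|)$ edges, contrary to {\bf D1} and {\bf D2}. Hence in each component at least half of the vertices of $R$ are poor, and $|R\cup N(R)|\leq2n/d^{25}$.

Each component of $J$ has at most one cycle. Otherwise it has a connected subgraph $J'$ with $\ex(J')=1$ that contains all $k$ of its vertices from $R$ and has no leaf outside $R$. The other vertices of $J'$ form an independent set, so there are at most $k+1$ of them. This contradicts {\bf D3}.

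Call the vertices outside $R\cup N(R)$ \emph{black}. Every vertex outside $R$ has at least 11 black neighbours in $G(d)$. So all vertices outside $R$ belong to the 3-core $K$ of $G$.

\medskip
{\bf Step 2: covering $R\cap V(K)$.}
In $J\cap K$ the vertices of $R$ have degree at least 3. Root each tree component of $J\cap K$ arbitrarily. In a unicyclic component, delete a cycle edge $uv$ with $u\in R$, choosing $v\notin R$ if possible, and root the resulting tree at $u$.

Working down from the roots, let each vertex of $R$ select one or two edges to its children, so that it lies on exactly two selected edges. Edges leading towards $v$ are selected first. This can always be done: every vertex of $R$ other than $v$ has at least two children, and if $v\in R$ then it has a child and the edge from its parent is selected. The selected edges form a set $\Pi$ of vertex disjoint paths. Their interior vertices are exactly those of $R\cap V(K)$.

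\medskip
{\bf Step 3: rotations.}
Let $\Gamma\subseteq K$ consist of $\Pi$, of 11 edges of $G(d)$ from each vertex outside $R$ to black vertices, and of the edges of $G(\sqrt d)$ that avoid $R$. It has at most $\sqrt d\,n$ edges. In $\Gamma$, every non-empty $X\subseteq[n]\setminus R$ with $|X|\leq n/10$ has more than $2|X|$ black neighbours outside $X$. This follows from {\bf D1} if $|X|\leq n/(3d^{20})$, and from {\bf D4} otherwise.

Let $\pi(\Gamma)$ be the least number of edges outside $\Gamma$ in a Hamilton cycle of the complete graph on $V(K)$ that contains $\Pi$. A \emph{booster} is a pair of vertices outside $R$ whose addition to $\Gamma$ lowers $\pi$. If $\pi(\Gamma)>0$, delete an edge outside $\Gamma$ from an optimal cycle. Fix one end of the resulting path, and perform P\'osa rotations using edges of $\Gamma$ from the other end to black vertices. These never delete an edge of $\Pi$, so the set $X$ of endpoints obtained avoids $R$. By P\'osa's argument \cite{P}, each black neighbour of $X$ outside $X$ is adjacent on the initial path to a member of $X$. Hence $|X|>n/10$. Rotating the other end of each of these paths gives at least $n^2/200$ boosters. The same holds after boosters have been added to $\Gamma$.

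The boosters are determined by $\Gamma$ and $R$, and they are not edges of $\Gamma$. Consider all pairs $(\Gamma,R)$ with at most $2\sqrt d\,n$ edges and at least $n^2/200$ boosters. The probability that, for one of them, $\Gamma\subseteq G(2d)$ and no booster lies in $G(d)$ is at most
\[
2^n\sum_{1\leq k\leq2\sqrt d\,n}\left(\frac{edn}k\right)^ke^{-dn/200}\leq e^{-n}.
\]
Outside this event we can add boosters from $G(d)$, which are edges of $K$, one at a time. After at most $n$ additions we have $\pi(\Gamma)=0$, so $K$ is Hamiltonian.
\end{proof}

\section{Conclusion}
Minimum degree three makes the random graph Hamiltonian w.h.p.\ at every possible density, and the 3-core is Hamiltonian from the moment it appears. The proof shows only existence, and it would be interesting to have an efficient algorithm for all $c>3/2$. Theorem \ref{th3} leaves open the borderline case in which the minimum of $\Phi$ equals 2 and is attained inside $(0,1)$.

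\end{document}
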